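\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Ch}{\mathcal C}
\newcommand{\En}{\mathcal E}
\newcommand{\cc}{\mathbf c}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jmp}{jump}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\noindent{\it Proof of claim.}}{\par\medskip}

\title{Integral and Real Least Areas in $\R^N$ Differ by a Factor $O(\log N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
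\maketitle

\begin{abstract}
The least area spanned by a closed curve and the flat norm of a $1$-current can be computed with real or with integer multiplicities. The real problems are convex, while the integer ones have actual surfaces as solutions. The optimal values can differ in $\R^4$, and their ratio was recently shown to be bounded in each fixed dimension.

We prove that for all integral $1$-currents in $\R^N$ the ratio is at most $C\log N$, with $C$ absolute. We also prove a bound that involves no dimension: a closed curve of length $L$ and real least area $A$ spans an integral current of mass $O(A\log(2+L^2/A))$. The main tool is a rounding procedure that turns a real surface into a Markov chain and writes the boundary, exactly, as an integer sum of loops of that chain.
\end{abstract}

\section{Introduction}

Plateau's problem asks for a surface of least area with a given boundary $T$. When $T$ is an integral cycle we may minimize over integral currents or over normal currents, and we call the two values $\Fill_\Z(T)$ and $\Fill_\R(T)$. The second problem is the convex relaxation of the first. It is the one solved by linear programming and certified by calibrations. The flat norm likewise has an integral version $\F_\Z$ and a real version $\F$.

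Ibrahim, Krishnamoorthy and Vixie \cite{IKV} asked when an integral current has an integral optimal flat norm decomposition. They proved that $\F_\Z=\F$ for $1$-currents in $\R^2$, and that equality fails for $1$-currents in $\R^N$ once $N\ge4$. This leaves the quantitative question: how much can be lost by insisting on integers, in arbitrary codimension?

\medskip
\noindent{\bfseries Contributions:}
We show that there is an absolute constant $C$ such that, for all $N\ge2$,
\begin{equation}\label{eq:main}
\Fill_\Z(T)\le C\log N\cdot\Fill_\R(T)\qquad\text{and}\qquad \F_\Z(T)\le C\log N\cdot\F(T).
\end{equation}
The first inequality holds for every integral $1$-cycle in $\R^N$ (Theorem~\ref{thm:main}) and the second for every integral $1$-current (Corollary~\ref{cor:flat}). On the way we prove the dimension-free inequality of the abstract (Corollary~\ref{cor:free}).

\medskip
\noindent{\bfseries Related Work:}
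Federer \cite{Fed74} proved that $\Fill_\R(T)=\lim_{q\to\infty}\Fill_\Z(qT)/q$, and that $\Fill_\R=\Fill_\Z$ for curves in $\R^3$. L.~C.~Young \cite{LCY}, White \cite{Wh84} and Morgan \cite{Mo84} found curves in $\R^4$ for which the two differ. Almgren worked on bounding the discrepancy \cite{Wh98}. R.~Young \cite{RY} proved $\Fill_\Z(T)\le C(q,N)\Fill_\Z(qT)$ for cycles of any dimension. Gennaioli, Marinucci, Rindler and Turnbull \cite{GMRT} then proved $\Fill_\Z\le C(N)\Fill_\R$ and $\F_\Z\le C(N)\F$, again in any dimension.

These theorems leave the dependence on $N$ unspecified. Both proofs pass through the cubical grid, and replacing a generic plane by grid squares already multiplies its area by a factor of order $N$. Our proof does not use either theorem. From \cite{RY} we take the strategy of improving a surface at the smallest scale where it is far from minimal. A concave cost on multiplicities, which we also use, plays a central role in \cite{GMRT}. Other borrowed tools are credited where they appear.

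\subsection{Definitions}

We follow \cite{Fed69}, and all currents have compact support. The mass of $X$ is $\M(X)$ and its mass measure is $|X|$. The flat norm $\F(T)$ is the least value of $\M(X)+\M(S)$ over decompositions $T=X+\partial S$. For $\F_\Z(T)$ we require $X$ and $S$ to be integral.

Fix an integer $q\ge1$. A \emph{chain} is $1/q$ times an integral current, and $\Ch_k$ is the group of $k$-chains. We write $X\equiv X'$ if $X-X'$ is integral. For a small constant $\kappa>0$, fixed later, put
\[
\cc_0(a)=\min\{\dist(a,\Z),\tfrac1{10}\},\qquad \cc(a)=\cc_0(a)+\kappa|a|.
\]
Both functions are even and subadditive. If $X\in\Ch_k$ has multiplicity $a(x)$, let $\mu_X=\cc(a)\mathcal H^k$ and let $\cc(X)$ be the total mass of $\mu_X$. Define $\cc_0(X)$ similarly. Then $\kappa\M(X)\le\cc(X)\le2\M(X)$, and $\cc_0(X)$ depends only on the congruence class of $X$.

The open $r$-neighborhood of a set $U$ is $U^r$. The notation $A\lesssim B$ means $A\le CB$ for a numerical constant $C$. Such constants never depend on $N$, $q$, $\kappa$, or the parameters $\epsilon$ and $H$ introduced below.

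\subsection{Overview}

A real surface with integral boundary defines a Markov chain whose net flow is that boundary. The frequencies with which this chain closes loops are the mean of a random \emph{integer} decomposition of the boundary (Lemma~\ref{lem:euler}). The chain moves diffusively, so filling the loops costs a bounded multiple of the real area at each dyadic scale, in any dimension (Theorem~\ref{thm:round}).

It remains to arrange that a typical part of the surface pays for only $O(\log N)$ scales. We reduce the surface to zero by modifications that preserve its boundary modulo $\Z$, always working near the smallest scale at which a definite saving is possible. Below that scale the surface is nearly minimal. Within $O(\log N)$ further scales most of it becomes flat or very sparse, and these parts can be cut along a planar triangulation (Lemma~\ref{lem:cut}). Only a small fraction of the mass then needs further work. Induction shows that each modification costs $O(\log N)$ times what it saves.

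\section{Preliminaries}

We will twice use a uniformly shifted grid of cubes $V$ of side $w$. On average a point lies in at most $(1+2/N)^N\le e^2$ of the sets $V^{w/N}$. By slicing, the total cost of the slices of a chain $X$ by the boundaries $\partial V$ has mean at most $2N\cc(X)/w$.

An integral $1$-cycle is a countable sum of closed curves whose lengths add up to its mass \cite[4.2.25]{Fed69}. Coning them gives $\Fill_\Z(T)\le\M(T)^2$. We also get the following approximation.

\begin{lemma}\label{lem:poly}
Let $P\in\Ch_1$ be a cycle and $t>0$. There is a finite sum $\hat P$ of closed polygons, each with coefficient $1/q$, such that $P-\hat P$ bounds a chain of mass at most $t\M(P)$. The edges have length at most $t$, and their coefficients sum to at most $3\M(P)/t$. If $P$ is integral we may take $q=1$.
\end{lemma}
\begin{proof}
Decompose $qP$ into closed curves and cone off those shorter than $t$. Cut each of the others into at least three arcs with lengths in $[t/3,t]$, and replace each arc by its chord.
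\end{proof}

As in \cite{IKV}, total unimodularity supplies integer solutions. We need it only for graphs.

\begin{lemma}\label{lem:lift}
Let $X\in\Ch_1$ and $b\in\Ch_0$ satisfy $b\equiv\partial X$ and $|b(A)|\le0.9$ for every set $A$. Let $\phi>0$ be continuous. In any neighborhood of $\spt X\cup\spt b$ there is a chain $\tilde X\equiv X$ with $\partial\tilde X=b$ and $\int\phi\,d|\tilde X|\lesssim\int\phi\,d\mu_X$.
\end{lemma}
When $\partial X$ is integral we can take $b=0$, and we call $\tilde X$ a \emph{closed lift} of $X$. Unless stated otherwise, $\phi=1$.
\begin{proof}
If $X=0$ then $b=0$, so assume $X\ne0$. By \cite[4.2.20]{Fed69}, $X=X'+X''$, where $X'$ is carried by a finite $C^1$ graph close to $\spt X$ and $\M(X'')+\M(\partial X'')$ is as small as we like. Once it is below $1/q$ we have $\partial X''=0$. Add the atoms of $b$ as vertices, and let $X^0\equiv X'$ have edge coefficients in $[-\frac12,\frac12]$.

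The $0$-chain $n=\partial X^0-b$ is integral. Hence $|n(A)|\le10|\partial X^0(A)|$ for every vertex set $A$. By the max-flow min-cut theorem, $n$ is the boundary of a real flow bounded on each edge by $10|X^0|$. The incidence matrix of a graph is totally unimodular, so $n=\partial Y$ for an integer flow $Y$ of no greater $\phi$-weighted mass. Take $\tilde X=X^0-Y+X''$.
\end{proof}

The next result rests on the regularity theory of \cite{DHMS}.

\begin{theorem}[{\cite[Section 2]{DMS}}]\label{thm:dms}
Let $p\ge3$. Suppose a representative mod $p$ is area minimizing mod $p$ in an open subset of $\R^N$, has no boundary mod $p$ there, and has density less than $p/2$ at every point there. Then its boundary as a current vanishes in that set.
\end{theorem}

\begin{lemma}\label{lem:real}
If $X\in\Ch_2$ and $P\equiv\partial X$ is a cycle, then $\Fill_\R(P)\lesssim\cc(X)+\M(P)^2$.
\end{lemma}
\begin{proof}
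Let $\ell=\M(P)>0$ and apply Lemma~\ref{lem:poly} with $t=\ell$. Let $P'$ be the average of the translates of $\hat P$ by $3j\ell e_1$, $1\le j\le k$, where $k$ is a large numerical constant. Put $p=kq$. Then $P-P'$ bounds a current of mass $\lesssim k\ell^2$ with multiplicities in $\frac1p\Z$. The multiplicities of $P'$ are at most $3/k$. From any point, the translates of one edge subtend a total angle $\lesssim\log k$.

Let $pY$ be an area minimizing representative mod $p$ with boundary $pP'$ mod $p$ \cite[4.2.26]{Fed69}. Then $\M(Y)\lesssim\cc(X)+k\ell^2$. Flowing $Y$ along a vector field $\xi$ and adding the surface swept out by $P'$ shows that
\[
\int\operatorname{div}_Y\xi\,d|Y|\le\int|\xi\wedge\vec P'|\,d|P'|.
\]
As in the extended monotonicity formula of \cite{EWW}, take $\xi(y)=(y-x)/\max\{\rho,|y-x|\}^2$. Its tangential divergence is $2\rho^{-2}$ in $B(x,\rho)$ and is nonnegative outside. The right side is at most the weighted angle subtended by $P'$ at $x$, which is $\lesssim(\log k)/k$. For large $k$ we get $|Y|(B(x,\rho))\le\rho^2/4$ for all $x$ and $\rho$.

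By Theorem~\ref{thm:dms}, $\partial Y$ is supported on $\spt P'$, so it is polygonal by the constancy theorem. Its multiplicities differ from those of $P'$ by integers. If they differed on some segment, $\partial Y$ would have multiplicity at least $\frac12$ there. The slices of $Y$ by small spheres of radius $\rho$ about a point of the segment would then have mass at least $\rho$, giving $|Y|(B(x,\rho))\ge\rho^2/2$. Hence $\partial Y=P'$.
\end{proof}

A \emph{circulation} on a finite set is a nonnegative matrix $F$ with zero diagonal such that $F(u):=\sum_vF(u,v)=\sum_vF(v,u)$ for all $u$. Put $|F|=\sum_uF(u)$. If $F$ is irreducible, it defines a stationary Markov chain with transition probabilities $F(u,v)/F(u)$. We erase each directed cycle from the trajectory at the moment it closes.

Let $\tau_F(A)$ be the total weight of the spanning forests directed toward the root set $A$, where weights are products of entries of $F$. The number $\tau_F=\tau_F(\{v\})$ does not depend on $v$. For a simple directed cycle $\gamma$ of weight $F(\gamma)$, put $w_F(\gamma)=F(\gamma)\tau_F(\gamma)/\tau_F$. We state the Qians' circulation formula with its minors written as forest sums.

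\begin{theorem}[{\cite[Chapter 1]{JQQ}}]\label{thm:qian}
The expected number of times that $\gamma$ is erased in $n$ steps is $(w_F(\gamma)/|F|+o(1))n$.
\end{theorem}

\section{Results}

\subsection{Rounding by loop erasure}

We identify antisymmetric matrices with formal $1$-chains.

\begin{lemma}\label{lem:euler}
Let $F$ be an irreducible circulation such that $F-F^{\mathsf T}$ has integer entries. There is a random finite family of simple cycles whose sum as a $1$-chain is always $F-F^{\mathsf T}$, and in which each cycle $\gamma$ of length at least three occurs $w_F(\gamma)$ times on average.
\end{lemma}
\begin{proof}
Suppose first that $F$ has integer entries, and view it as an Eulerian digraph with distinguishable parallel arcs. Fix an arc $e$ from $u$ to $v$, and take a uniformly random Euler tour that starts at $v$ and ends with $e$. Loop erasure partitions the arcs into simple cycles.

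The law of this partition does not depend on $e$. Indeed, by Viennot's bijection between closed walks and pyramids of cycles \cite{Vi}, the tours giving a prescribed partition correspond to the acyclic orientations of its intersection graph whose only sink is the cycle containing $e$. By a theorem of Greene and Zaslavsky \cite{GZ}, the number of acyclic orientations with a prescribed unique sink is the same for every choice of sink. (See \cite{CO} for this correspondence in the setting of Euler tours.)

The cycle containing $e$ consists of $e$ and the path of last exits from $v$ to $u$. By the BEST theorem, the last exits form a uniform spanning tree directed toward $u$. So a given cycle $\gamma$ through $e$ occurs with probability $\tau_F(\gamma)/\tau_F$. Since $e$ is arbitrary, summing over parallel arcs gives $w_F(\gamma)$.

In general write $F=A+W$ with $W=\min(F,F^{\mathsf T})$, so that $A$ has integer entries. Let $F'=A+W'$, where $W'(u,v)=W'(v,u)$ is Poisson with mean $W(u,v)$, independently for different pairs $\{u,v\}$. A tree uses each pair at most once. So does a cycle of length at least three together with a forest rooted on it. Thus
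\[
\E\,\tau_{F'}=\tau_F,\qquad \E\,F'(\gamma)\tau_{F'}(\gamma)=F(\gamma)\tau_F(\gamma),
\]
and both random variables vanish unless $F'$ is irreducible. Bias the law of $F'$ by $\tau_{F'}/\tau_F$ and apply the integer case.
\end{proof}

For a sequence $x_0,\dots,x_n$ in $\R^N$, let $\jmp_\lambda(x)$ be the largest number of nonoverlapping time intervals $[s,t]$ with $|x_t-x_s|\ge\lambda$.

\begin{lemma}\label{lem:loops}
Map the vertices of a walk to points $x_0,\dots,x_n\in\R^N$, and regard its erased cycles $\gamma$ as polygons. For $0<D\le\infty$,
\[
\sum_\gamma\min\{\Fill_\Z(\gamma),D^2\}\lesssim\sum_{\lambda\in2^\Z}\min\{\lambda,D\}^2\jmp_\lambda(x).
\]
\end{lemma}
\begin{proof}
For each $\lambda$, mark successively the first time at which the walk is at distance at least $\lambda$ from its position at the previous mark, starting from time $0$. Cut the time interval at each new mark and one step before it. This makes at most $2\jmp_\lambda(x)$ cuts, and each resulting interval is a single step or has image of diameter less than $2\lambda$. Insert all these cuts one at a time in order of decreasing $\lambda$, and then cut at all remaining times. We obtain a binary tree of splittings $I=I'\cup I''$. A new cut belonging to $\lambda$ splits an interval with $\diam x(I)\le4\lambda$, and the remaining cuts split intervals with $\diam x(I)=0$.

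The steps of a cycle $\gamma$ that lie in $I$ form a path. Let $\gamma_I$ be its chord. Then $\gamma$ is the sum over all splittings of $\gamma_{I'}+\gamma_{I''}-\gamma_I$. This term bounds a triangle of area at most $(\diam x(I))^2$, and it vanishes unless $\gamma$ has steps in $I'$, in $I''$ and outside $I$.

At most one cycle has this property. For such a cycle, one of $I'$ and $I''$ lies between its first and last steps, and no cycle erased later has a step there. Each splitting is therefore charged at most once.
\end{proof}

\begin{theorem}\label{thm:round}
Let $\Lambda\ge2$ and $m,r>0$. Let $0=P_0,P_1,\dots,P_G$ be cycles in $\Ch_1$, with $P_G$ integral, such that
\[
\M(P_g)\le\Lambda^gm/r,\qquad \Fill_\R(P_g-P_{g-1})\le2^{-g}m\qquad(1\le g\le G).
\]
Suppose that $m\le\Lambda^2r^2$, or that all $P_g$ lie in one set of diameter at most $\Lambda r$. Then $\Fill_\Z(P_G)\lesssim m\log\Lambda$.
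\end{theorem}
\begin{proof}
Put $m_g=2^{-g}m$ and $t_g=r(2\Lambda)^{-g}$. Apply Lemma~\ref{lem:poly} to $P_g$ at scale $t_g$, with $q=1$ when $g=G$. It suffices to fill $\hat P_G$. Give each polygon its own abstract vertices. Let $\mathcal V$ be the set of all these vertices, $x:\mathcal V\to\R^N$ their positions, and $A_g$ the antisymmetric matrix of $\hat P_g-\hat P_{g-1}$.

\begin{claim}
There is a symmetric matrix $W_g\ge|A_g|$ with zero diagonal whose energy $\En_g(f)=\sum_{\{u,v\}}W_g(u,v)|f_u-f_v|^2$ satisfies
\begin{equation}\label{eq:sector}
\Big|\sum_{u,v}A_g(u,v)f_uh_v\Big|^2\le\En_g(f)\En_g(h)\quad\text{for all }f,h:\mathcal V\to\R,
\end{equation}
and such that $\En_g(x)\lesssim m_g$ and $\sum_{u,v}W_g(u,v)\lesssim m_g/t_g^2$.
\end{claim}
\begin{subproof}
Adjoin points of $\R^N$ as auxiliary vertices. We construct a formal $2$-chain $\sum b_\Delta\Delta$ with boundary $A_g$ whose \emph{size} $\sum|b_\Delta|(\diam\Delta)^2$ is $\lesssim m_g$.

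Join each abstract polygon to its image by a strip with two degenerate triangles per edge. These strips have size $\lesssim m_g$. The image of $A_g$ has a real polyhedral filling of mass $\lesssim m_g$ \cite[4.1.23, 4.2.24]{Fed69}. Triangulate each face along a square grid of mesh $\delta$ in its plane, which gives size $\lesssim m_g$ for small $\delta$. The formal boundary of this chain and the image of $A_g$ have a common subdivision. By repeated bisection, an edge of length $\ell$ differs from any of its subdivisions by the boundary of a degenerate chain of size $\lesssim\ell^2$. Matching the two boundaries thus adds size $\lesssim m_g$, plus a term that tends to zero with $\delta$.

Let each triangle add $|b_\Delta|$ to the weight of its three edges. For a single triangle, the sum in \eqref{eq:sector} is $(f_2-f_1)(h_3-h_1)-(f_3-f_1)(h_2-h_1)$. So \eqref{eq:sector} holds on the enlarged vertex set by Cauchy--Schwarz. Only the strips touch $\mathcal V$, so the weighted degrees on $\mathcal V$ sum to $\lesssim m_g/t_g^2$.

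Now minimize the energy over the values at auxiliary vertices. By the star--mesh transformation the result is an energy on $\mathcal V$ with nonnegative weights, and it still satisfies \eqref{eq:sector}. Neither the energy of $x$ nor the degrees, which are the energies of indicator functions, have increased. Finally add $|A_g|$.
\end{subproof}

Let $F_g=W_g+\frac12A_g$ and $F=\sum_gF_g$. Then $F$ is a circulation and $F-F^{\mathsf T}=\hat P_G$. We assume $F$ irreducible; otherwise the estimates below are summed over its components. Run the stationary chain $u_0,\dots,u_n$, and label a step $(u,v)$ by $g$ with probability $F_g(u,v)/F(u,v)$. Let $x^g_i$ be the sum of the displacements of the steps labeled $g$ up to time $i$.

\begin{claim}
$|F|\,\E\jmp_\lambda(x^g)\lesssim n\,m_g\min\{\lambda^{-2},t_g^{-2}\}$.
\end{claim}
\begin{subproof}
The second bound follows by counting the steps labeled $g$. For the first we use a forward--backward martingale decomposition \cite{LZ,NPSS}, with the sector condition \eqref{eq:sector} in place of reversibility. By \eqref{eq:sector} and Riesz representation in each coordinate, there is $\chi:\mathcal V\to\R^N$ with $\En_g(\chi)\le\En_g(x)$ and
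\[
\sum_vW_g(u,v)(\chi_u-\chi_v)=\sum_vA_g(u,v)(x_v-x_u)\quad\text{for all }u.
\]
With $\phi^\pm(u,v)=\frac12(x_v-x_u)\pm\frac14(\chi_v-\chi_u)$, this identity says that
\[
a(u):=\frac1{F(u)}\sum_vF_g(u,v)\phi^+(u,v)=-\frac1{F(u)}\sum_vF_g(v,u)\phi^-(v,u).
\]
Let $\phi_i^\pm=\phi^\pm(u_{i-1},u_i)$ if step $i$ is labeled $g$, and $\phi_i^\pm=0$ otherwise. Then
\[
x^g_i-x^g_{i-1}=[\phi_i^+-a(u_{i-1})]+[\phi_i^-+a(u_i)]+[a(u_{i-1})-a(u_i)].
\]
The first bracket is a martingale difference, and the second is one in reversed time. The variables $\phi_i^\pm$ and $a(u_i)$ have second moments $\lesssim m_g/|F|$.

For a martingale $M$ in $\R^N$, stop each time it has moved by $\lambda/2$. Every jump of size $\lambda$ contains such a stopping time, so orthogonality gives $\lambda^2\E\jmp_\lambda(M)\le4\E|M_n-M_0|^2$. Also $\lambda^2\jmp_\lambda(a(u_\cdot))\le8\sum_i|a(u_i)|^2$. A jump of size $\lambda$ in $x^g$ is a jump of size $\lambda/3$ in one of the three parts, and the claim follows.
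\end{subproof}

In the same way $\jmp_\lambda(x(u_\cdot))\le\sum_g\jmp_{\lambda/(2g^2)}(x^g)$. Let $n\to\infty$ in Theorem~\ref{thm:qian} and Lemma~\ref{lem:loops}. For the random family of Lemma~\ref{lem:euler} and $r\le D<\infty$, we obtain
\begin{equation}\label{eq:exp}
\E\sum_\gamma\min\{\Fill_\Z(\gamma),D^2\}\lesssim\sum_gg^4m_g\sum_{\lambda\in2^\Z}\frac{\min\{\lambda,D\}^2}{\max\{\lambda,t_g\}^2}\lesssim m\log\frac{\Lambda D}r.
\end{equation}
If $m\le\Lambda^2r^2$, take $D$ to be a large constant times $\Lambda^2r$. Then the expectation is less than $D^2$, so in an outcome that does not exceed the expectation no term is truncated. Under the diameter assumption, take $D=\infty$ and note that only $\lambda\le\Lambda r$ contribute. In both cases $\hat P_G=\sum\gamma$ has an integral filling of mass $\lesssim m\log\Lambda$.
\end{proof}

\begin{corollary}\label{cor:free}
If $T\ne0$ is an integral $1$-cycle in any Euclidean space, $L=\M(T)$ and $A=\Fill_\R(T)$, then $\Fill_\Z(T)\lesssim A\log(2+L^2/A)$.
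\end{corollary}
\begin{proof}
Take $G=1$, $m=2A$, $r=\sqrt A$ and $\Lambda=2+L/\sqrt A$.
\end{proof}

\subsection{Stable chains}

We use four absolute constants, chosen in this order: $\epsilon$ small, $H$ a large integer, $\kappa$ much smaller than $\epsilon$ and $1/H$, and $N_0$ large in terms of the others. We assume $N\ge N_0$ and put $\Lambda=N^{10}$.

Let $S\in\Ch_2$ have integral boundary $T$, and write $\mu=\mu_S$. A bounded Borel set $U$ is \emph{admissible} if
\[
\sigma_U=\partial(S\res U)-T\res U
\]
has finite mass. Then $S\res U$ and $\sigma_U$ are chains, and $\partial\sigma_U$ is integral. We call $S$ \emph{stable at scale $r$} if
\begin{equation}\label{eq:stable}
\mu(U)\le\cc(Y)+\kappa^2\big(\mu(U^r)+r\M(\sigma_U)+r\M(\partial Y)\big)
\end{equation}
whenever $U$ is admissible, $Y\in\Ch_2$, $\partial Y\equiv\sigma_U$ and $\diam(U\cup\spt Y)\le\Lambda r$.

Until Theorem~\ref{thm:main} we fix $0<r_0\le R$ and assume that $S$ is stable at all scales in $[r_0,R)$. Let $\Pi_y$ be the affine tangent plane of $S$ at $y$, which exists $\mu$-almost everywhere. Put
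\[
\theta(x,t)=\frac{\mu(B(x,t))}{t^2},\qquad \bar\theta(x,t)=\frac1{t^4}\int_{B(x,t)}(t^2-|y-x|^2)\,d\mu(y).
\]
Note that $\bar\theta(x,t)\le\theta(x,t)\le6\,\bar\theta(x,2t)$.

\begin{lemma}\label{lem:mono}
There are numerical constants $c,C>0$ such that, for all $x$ and $Nr_0\le t<R$,
\[
\bar\theta(x,t/100)+\frac c{t^4}\int_{B(x,t)}\dist(x,\Pi_y)^2\,d\mu(y)\le(1+C\kappa)\,\bar\theta(x,2t).
\]
\end{lemma}
\begin{proof}
Take $x=0$ and $s\in[t/100,2t]$, and write $B_\rho=B(0,\rho)$ and $\sigma_\rho=\sigma_{B_\rho}$. For almost every $\rho<(1-\kappa)s$, let $Y$ be the cone over a closed lift of $\sigma_\rho$. It is congruent to the cone over $\sigma_\rho$, so $\cc_0(Y)\le\frac\rho2\cc(\sigma_\rho)$. Stability at scale $\kappa s$ gives
\[
\mu(B_\rho)\le\tfrac\rho2\cc(\sigma_\rho)+C\kappa\big(s\,\cc(\sigma_\rho)+\mu(B_s)\big).
\]
Multiply by $\rho$ and integrate over $(0,s)$, using $\mu(B_\rho)\le\mu(B_s)$ for the remaining $\rho$. Let $y^\top$ and $y^\perp$ be the tangential and normal parts of $y$. The coarea formula and the inequality $|y||y^\top|\le|y|^2-\frac12|y^\perp|^2$ yield
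\[
\int_{B_s}\big(s^2-2|y|^2+\tfrac12|y^\perp|^2\big)\,d\mu\le C\kappa s^2\mu(B_s).
\]
Thus $s\bar\theta'\ge s^{-4}\int_{B_s}|y^\perp|^2d\mu-C\kappa\theta$. Since $2\theta=s\bar\theta'+4\bar\theta$, there is $0<\alpha\lesssim\kappa$ with
$(s^\alpha\bar\theta)'\ge\frac12s^{\alpha-5}\int_{B_s}|y^\perp|^2d\mu$. Integrate from $t/100$ to $2t$ and use $|y^\perp|=\dist(0,\Pi_y)$.
\end{proof}

A point $y\in\spt\mu$ with a tangent plane is \emph{flat at scale $t$} if $M=\mu(B(y,t))$ satisfies
\begin{equation}\label{eq:flat}
M\le10^6\mu(B(y,t/100))\qquad\text{and}\qquad\int_{B(y,t)}\dist(x,\Pi_y)^2\,d\mu(x)\le\epsilon t^2M.
\end{equation}
We then call $B(y,t/100)$ a \emph{core} of scale $t$. For a linear map $\pi:\R^N\to\R^2$, let $J(x)$ be its Jacobian on $\Pi_x$, and let $X_u$ be the slice of a $2$-chain $X$ over $u\in\R^2$. We call $\pi$ \emph{Gaussian} if its entries are independent standard normal variables.

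\begin{lemma}\label{lem:flat}
Let $y$ be flat at scale $t\in[Nr_0,R)$. There are a ball $B=B(y,\rho)$ with $t/2<\rho<3t/4$ and a number $a$ with $\cc_0(a)\lesssim M/t^2$ for which the following holds. Let $D=B\cap\Pi_y$. Given $\pi$, let $g(u)$ and $a(u)$ be the sums of the coefficients of $(S\res B)_u$ and $(aD)_u$. Call $u$ \emph{good for $B$} if
\[
e(u):=\big|\cc((S\res B)_u)-\cc_0(a(u))\big|+\cc_0(g(u)-a(u))\le\cc_0(a)/10,
\]
and let $B'$ be the set of $x\in B$ such that $\pi x$ is not good.
\begin{enumerate}
\item[(i)] If $\pi$ is the orthogonal projection onto $\Pi_y$, then $\mu(B')+\mu(B\cap\{J<\frac12\})\lesssim\sqrt\epsilon M$.
\item[(ii)] If $\pi$ is Gaussian, then $\E\int_{B'}J\,d\mu\lesssim\sqrt\epsilon M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\rho$ so that $\sigma=\sigma_B$ has $\cc(\sigma)\lesssim M/t$ and $\int\dist(\cdot,\Pi_y)\,d\mu_\sigma\lesssim\sqrt\epsilon M$. On $\partial B$ we have $\dist(\cdot,\partial D)\le2\dist(\cdot,\Pi_y)$. Lemma~\ref{lem:lift} with $\phi=\dist(\cdot,\partial D)+\sqrt\epsilon\,t$ gives a closed lift $\tilde\sigma$ in $B(y,t)$ with
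\[
\M(\tilde\sigma)\lesssim M/t,\qquad\int\dist(\cdot,\partial D)\,d|\tilde\sigma|\lesssim\sqrt\epsilon M.
\]
Projecting $\tilde\sigma$ to $\Pi_y$ sweeps out mass $\lesssim\sqrt\epsilon M$. The projection bounds a BV function $f$ with $\int|f|\lesssim M$. Let $a\in\frac1q\Z$ be a median of $f$ on $D$. The weighted Poincar\'e inequality in $D$ \cite{DD}, and radial integration outside $D$, give
\[
\int|f-a1_D|\lesssim\int\dist(\cdot,\partial D)\,d|\nabla f|\lesssim\sqrt\epsilon M.
\]
So $\tilde\sigma=\partial(aD+W)$ with $\M(W)\lesssim\sqrt\epsilon M$ and $|a|t^2\lesssim M$. Stability at scale $t/4$ now gives
\begin{equation}\label{eq:excess}
\mu(B)\le\cc_0(a)\mathcal H^2(D)+C\sqrt\epsilon M.
\end{equation}

The chain $\pi_\#(S\res B-aD-W)$ in $\R^2$ has integral boundary, so it is integral. Hence $\cc_0(g(u)-a(u))\le\M(W_u)$, and
$\cc((S\res B)_u)\ge\cc_0(g(u))\ge\cc_0(a(u))-\M(W_u)$. By the area formula,
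\[
\int e\,du\le\int_BJ\,d\mu-\cc_0(a)\mathcal H^2(\pi D)+3\int\M(W_u)\,du.
\]
With \eqref{eq:excess} this gives $\int e+\int_B(1-J)\,d\mu\lesssim\sqrt\epsilon M$ in case (i). It gives $\E\int e\lesssim\sqrt\epsilon M$ in case (ii), because the mean Jacobian is the same on every plane. Finally $\cc((S\res B)_u)\le11e(u)$ when $u$ is not good, so $\int_{B'}J\,d\mu\le11\int e$.
\end{proof}

Density ratios can be exponential in $N$. The next lemma reduces them within $O(\log N)$ dyadic scales. Its doubly logarithmic potential resembles that of Seymour's region growing \cite{Se}.

\begin{lemma}\label{lem:density}
Let $U$ be bounded, $N^{6H}r_0\le r\le2R$ and $\mu(U^r)\le m$. For some $s\in[N^{-6H}r,r/N]$,
\[
\mu\{x\in U^{r/2}:\theta(x,s)>N\}\lesssim m/H.
\]
\end{lemma}
\begin{proof}
Let $n=\lceil H\log N\rceil$ and $s_j=100^{-j}r/N$ for $0\le j\le n$. Put
\[
h_j=\log\theta(\cdot,s_j),\qquad\psi_j=\log\max\{h_j,H\},\qquad\varrho(x)=\frac{\mu(B(x,s_0))}{\mu(B(x,s_n))}.
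\]
Since $h_{j+1}\le h_j+10$, we have $\psi_{j+1}-\psi_j\le10/H$. A ball of radius $s_0$ is covered by $A=(CN^{5H})^N$ sets of diameter less than $s_n$, so Fubini's theorem gives $\int_{U^{3r/4}}\varrho\,d\mu\le Am$. Moreover
\[
\psi_0-\psi_n\le\log(1+\log\varrho)\le\log(1+\log A)+\varrho/A.
\]
Therefore $\sum_{j<n}\int_{U^{3r/4}}(\psi_j-\psi_{j+1})_+\,d\mu\lesssim m\log N$. Fix $j<n$ such that all points of $U^{3r/4}$ outside a set of measure $\lesssim m/H$ are \emph{slow}, meaning that $\psi_j-\psi_{j+1}\le0.01$. Put $s=s_j$ and $t=s_{j+1}$.

For $0\le k\le H$ let $E_k$ be the set of slow points of $U^{(3/4-k/(4H))r}$ with $h_j\ge2^{k+1}H$. On these sets $h_{j+1}\ge0.99h_j$. It follows that a slow point within $3t$ of $E_{k+1}$ lies in $E_k$. By pigeonhole, one of the sets $E=E_{k+1}$ has $\mu(E^{3t}\setminus E)\lesssim m/H$. For $N\ge N_0$ this set contains all slow points of $U^{r/2}$ with $\theta(x,s)>N$. It remains to prove $\mu(E)\lesssim m/H$.

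Let $\mathcal Z$ be a maximal $2t$-separated subset of $E$. Choose $\rho\in(2t,3t)$ so that $O=\mathcal Z^\rho\supset E$ has $t\,\cc(\sigma_O)\lesssim m/H$. Let $\mathcal K$ be the complex whose simplices are the subsets of $\mathcal Z$ of diameter at most $8t$.

We count its triangles. Let $z\in\mathcal Z$. The point $z$ and each of its neighbors $z'$ satisfy
$\theta(z',t)\ge\theta(z',100t)^{0.99}\gtrsim\theta(z,9t)^{0.99}$, and the balls $B(z',t)\subset B(z,9t)$ are disjoint. So $z$ has $\lesssim\theta(z,9t)^{0.01}$ neighbors, and it lies in $\lesssim\theta(z,t)^{1/2}\le e^{-H/2}\theta(z,t)$ triangles. In all, $\mathcal K$ has $\lesssim e^{-H/2}m/t^2$ triangles.

Take a random grid of side $N^3t$. For a cube $V$, let $\mathcal K_V$ be the full subcomplex on the vertices within $3t$ of $V$, and let $n_V$ be its number of triangles. A partition of unity for the balls $B(z,3t)$ maps a neighborhood of $\overline{O\cap V}$ to $\mathcal K_V$. Take a closed lift $\tilde\sigma$ of $\sigma_{O\cap V}$ in this neighborhood. Apply Lemma~\ref{lem:poly} at scale $t$ and move each vertex by at most $3t$ to a vertex of $\mathcal K_V$. This gives a simplicial cycle $\hat\sigma$, and $\tilde\sigma-\hat\sigma$ bounds mass $\lesssim t\,\cc(\sigma_{O\cap V})$ in $\R^N$.

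Each arc of $\tilde\sigma$ maps into a simplex containing the edge that replaces it, and each discarded short curve maps into a simplex. So $\hat\sigma$ is homologous in $\mathcal K_V$ to the image of $\tilde\sigma$. Since $\tilde\sigma\equiv\partial(S\res(O\cap V))$, the cycle $\hat\sigma$ is congruent to the boundary of a simplicial $2$-chain, whose coefficients we reduce to $[-\frac12,\frac12]$. Use this chain plus the filling of $\tilde\sigma-\hat\sigma$ in \eqref{eq:stable} at scale $t$:
\[
\mu(O\cap V)\lesssim t\,\cc(\sigma_{O\cap V})+t^2n_V+\kappa^2\mu((O\cap V)^t).
\]
Summing over $V$ and averaging over grids gives $\mu(O)\lesssim(1/H+N^{-2}+e^{-H/2}+\kappa^2)m$.
\end{proof}

\subsection{Cutting and the main theorem}

A \emph{window} $(U,Z,r,m)$ consists of an admissible set $U$, a cycle $Z\equiv\sigma_U$, and numbers $0<r\le2R$ and $m$ such that
\[
\mu(U^r)+r\M(\sigma_U)+r\M(Z)+\Fill_\R(Z)\le m,
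\]
and such that either $m\le\Lambda^2r^2$ or $\diam(U\cup\spt Z)\le\Lambda r$. Our goal is to fill the integral cycle $\partial(S\res U)-Z$.

\begin{lemma}\label{lem:cut}
There is $\Lambda_1=N^{C(\epsilon,H)}\ge\Lambda$ with the following property. Let $U$ be admissible, $\Lambda_1r_0\le r\le2R$ and $\mu(U^r)+r\M(\sigma_U)\le m$. Then there are finitely many windows $(Q,Z_Q,r_Q,m_Q)$, with disjoint $Q\subset U$, $\spt Z_Q\subset U^r$ and $r_Q\le r/2$, such that for $U'=U\setminus\bigcup Q$ and $r'=r/\Lambda_1$:
\begin{enumerate}
\item[(a)] $\mu((U')^{r'})+r'\M(\sigma_{U'})\le m/4$;
\item[(b)] $\M(\sum_QZ_Q)\le m/r'$;
\item[(c)] $\sum_Qm_Q\lesssim m$ and $\sum_{r_Q>r_0}m_Q\lesssim\epsilon^{1/16}m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $s$ from Lemma~\ref{lem:density} and let $E=\{x\in U^{r/2}:\theta(x,s)\le N\}$. Put $t_j=200^{-j}s/10$, and let $n$ be the last index with $t_n\ge Nr_0$. Let $E_0=E^{t_0}$. For $j\le n$, obtain $E_{j+1}$ from $E_j$ by deleting all cores of scale $t_j$. We first count scales with the monotonicity formula, in the spirit of \cite{CN}.

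\begin{claim}\label{cl:decay}
For some $1\le k\lesssim\epsilon^{-1}\log N$ we have $\sum_{j=k-1}^n\int_{E_j}\theta(x,t_j)\,d\mu\le N^{-10}m$.
\end{claim}
\begin{subproof}
Let $G_j=E_j^{2t_j}$ and $I_j=\int_{G_j}\bar\theta(x,2t_j)\,d\mu$, so that $I_0\lesssim Nm$. No point $y\in G_{j+1}$ is flat at scale $t_j$, and $B(y,t_j)\subset G_j$ for each such point. Split $I_{j+1}=I'+I''$, where $I'$ comes from the points that fail the first condition in \eqref{eq:flat}.

At those points $\bar\theta(y,2t_j)\ge2\bar\theta(y,t_j/100)$. Using Lemma~\ref{lem:mono} at the other points, we get $I_{j+1}+I'\le(1+C\kappa)I_j$. Integrating Lemma~\ref{lem:mono} over $x\in G_j$ and exchanging the integrals in $x$ and $y$ gives $I_{j+1}+c\epsilon I''\le(1+C\kappa)I_j$. Since $\kappa\ll\epsilon$, adding these shows $I_{j+1}\le(1-c'\epsilon)I_j$, which implies the claim.
\end{subproof}

Put $w=t_k/N$ and $w'=w/N^5$. We choose $\Lambda_1$ so large that $r'\le w'/N^3$ always holds. Then $k<n$ and $t_n\le w'/N$.

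Among the cores of scales $t_0,\dots,t_n$ that meet $E_0$, choose a maximal disjoint family greedily by decreasing scale. Write $y_i$ and $\ell_i$ for their centers and scales, and $B_i$ and $a_i$ for the data of Lemma~\ref{lem:flat}. Then $\sum_i\mu(B(y_i,\ell_i))\lesssim m$. For $x\in E_0$ let $j(x)\le n$ be the last index with $x\in E_{j(x)}$. If $x\notin E_{n+1}$, we \emph{assign} to $x$ an index $i(x)=i$ with $\ell_i\ge t_{j(x)}$ and $|x-y_i|\le3\ell_i/100$.

Take a random grid of side $w$ and write $V^+=V^{w/N}$. We work only with the cubes for which $V^+$ meets $E$, so that $V^+\subset E_0$. If $V^+$ lies in some $B_i$, call $V$ \emph{flat}, and let $\pi$ be the orthogonal projection for one such ball. Otherwise call $V$ \emph{sparse}, and let $\pi$ be a Gaussian map, common to all sparse cubes and independent of the grid. An assigned point of a sparse $V^+$ has $\ell_{i(x)}\le t_k$. On each $V^+$ put
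\[
\omega(x)=1+\|\pi|_{\Pi_x}\|^2,\qquad\hat\mu=\omega\mu,\qquad X=S\res(U\cap V).
\]

\begin{claim}\label{cl:fibers}
The grid and $\pi$ can be chosen with $\|\pi\|\le N$, and a set of \emph{bad} points can be chosen in each $V^+$, so that the following holds. The measures $\nu_V=\pi_\#(\hat\mu\res\mathrm{bad})$ satisfy
\[
\sum_V\hat\mu(V^+)\lesssim m,\qquad\sum_V\nu_V(\R^2)\lesssim\epsilon^{1/16}m,\qquad\sum_V\M(\sigma_{U\cap V})\le N^2m/w.
\]
For each $V$ there is an interval $I$ of length at most $\frac34$ such that, for every disc $D$ of radius $\rho\ge t_n$:
\begin{enumerate}
\item[(i)] the points of $V^+\cap\pi^{-1}D$ that are not bad have $\hat\mu$-measure $\lesssim\rho^2$;
\item[(ii)] all $u\in D$ outside a set of area $\lesssim\nu_V(D)+\rho^2/N$ are \emph{fine}, meaning that some $\tilde X_u\equiv X_u$, supported on the atoms of $X_u$, has $\tilde X_u(A)\in I$ for every set $A$.
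\end{enumerate}
\end{claim}
\begin{subproof}
For a flat cube the bad points are those counted in Lemma~\ref{lem:flat}(i), and (i) follows from the area formula. Reduce $a_i$ modulo $\Z$ to $a\in[-\frac12,\frac12]$, and let $I=[\min(0,a)-0.12,\ \max(0,a)+0.12]$. A slice of $S\res B_i$ over a good point has cost at most $0.11$. If none of its atoms has $\cc_0=0.1$, use the representatives nearest to zero. Otherwise exactly one atom does, the others have total cost at most $0.01$, and that atom has a representative within $0.02$ of $a$. Since $X_u$ is a restriction of this slice, good points are fine. Points with $\cc(X_u)\le0.01$ are fine too, and (ii) follows.

For sparse cubes, consider all $x\in E_0$ that are unassigned or have $\ell_{i(x)}\le t_k$. If $x$ is assigned, let $f(x)$ be the sum of $\cc_0(a_i)$ over the indices with
\[
\ell_{i(x)}\le\ell_i\le t_k,\qquad|x-y_i|\le2t_k,\qquad|\pi(x-y_i)|\le N\ell_i.
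\]
If $x$ is unassigned, let $f(x)=t_n^{-2}\mu\{z\in B(x,t_k):|\pi(x-z)|\le t_n\}$. The probability that $|\pi v|\le\rho$ is at most $\rho^2/|v|^2$. Also $\cc_0(a_i)\ell_i^2$ is at most a constant times the mass of the $i$th core, and the cores are disjoint. In both cases, therefore,
\[
\E f(x)\lesssim N^2\int_{B(x,3t_k)}\frac{d\mu(z)}{\max\{|x-z|,t_{j(x)}\}^2}\lesssim N^2\sum_{j=k-1}^{j(x)}\theta(x,t_j).
\]
Call $x$ bad if $\omega(x)>\epsilon^{-1/4}\min\{1,J(x)\}$, or if $f(x)>N^{-3}$, or if $x$ is assigned and $\pi x$ is not good for $B_{i(x)}$.

The restriction of $\pi$ to a plane is a $2\times2$ Gaussian matrix. So the first event has probability $\lesssim\epsilon^{1/8}$, and by Cauchy--Schwarz it accounts for mean $\hat\mu$-measure $\lesssim\epsilon^{1/16}m$. Outside the first event, the second accounts for $\lesssim N^{-4}m$ by Claim~\ref{cl:decay}, and the third for $\lesssim\epsilon^{1/4}m$ by Lemma~\ref{lem:flat}(ii). The bad sets do not depend on the grid. Markov's inequality thus gives a choice with $\|\pi\|\le N$ and the three displayed bounds.

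In a fiber of a sparse $V^+$, consider the assigned points that are not bad, and take one, $x$, with $\ell_{i(x)}$ smallest. Every index assigned to these points is counted in $f(x)$, and contributes cost at most $1.1\cc_0(a_i)$ to the fiber. So the projection of their $\hat\mu$-measure has density at most $1/N$. The unassigned points that are not bad have $\hat\mu$-measure at most $t_n^2/N$ over any disc of diameter $t_n$. This proves (i) with the stronger bound $\lesssim\rho^2/N$. Then (ii) follows with $I=[-0.01,0.01]$, since $\cc(X_u)>0.01$ whenever $u$ is not fine.
\end{subproof}

We now triangulate the image plane of each cube $V$. Let $Z$ be a closed lift of $\sigma_{U\cap V}$ in $V^+\cap U^r$, and put $\beta_V=N\pi_\#(|Z|+|\sigma_{U\cap V}|)$. Then $w'\sum_V\beta_V(\R^2)\lesssim m/N^2$. For a small numerical constant $\delta$, call a disc $D=D(v,\rho)$ with $t_n\le\rho\le w'$ \emph{irregular} if $\nu_V(D)+\rho\beta_V(D)>\delta\rho^2$. Define
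\[
h(u)=\max\Big\{t_n,\ \sup_{D(v,\rho)\text{ irregular}}\big(\rho-|u-v|/100\big)\Big\},\qquad\Omega_V=\{h>t_n\}.
\]
The set $\Omega_V$ is covered by the $300$-fold enlargements of a family of disjoint irregular discs. Hence Claim~\ref{cl:fibers} gives
\begin{equation}\label{eq:omega}
\sum_V\hat\mu(V^+\cap\pi^{-1}\Omega_V)\lesssim\epsilon^{1/16}m.
\end{equation}

The function $h$ is $\frac1{100}$-Lipschitz. Subdividing Whitney squares gives a triangulation of $\R^2$ with angles bounded below, in which the triangles at $u$ have diameter comparable to $h(u)$ and at most $h(u)/100$. It remains a triangulation if each vertex moves within a disc whose radius is a small fixed multiple of $h$. For each triangle $\Delta$ fix $u_\Delta\in\Delta$ and put
\[
h_\Delta=h(u_\Delta),\qquad D_\Delta=D(u_\Delta,h_\Delta),\qquad\hat\mu_\Delta=\hat\mu(V^+\cap\pi^{-1}D_\Delta).
\]
The discs $D_\Delta$ have bounded overlap, and $D_\Delta\subset\Omega_V$ if $h_\Delta>2t_n$. Only the finitely many triangles for which $D_\Delta$ meets $\pi(V^+)$ matter. We \emph{keep} $\Delta$ if $h_\Delta\le w'/2$. In that case $D(u_\Delta,2h_\Delta)$ is not irregular, so
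\begin{equation}\label{eq:kept}
\nu_V(D_\Delta)\le4\delta h_\Delta^2,\qquad\beta_V(D_\Delta)\le2\delta h_\Delta,\qquad\hat\mu_\Delta\lesssim h_\Delta^2.
\end{equation}

\begin{claim}
The vertices can be moved so that, for each kept $\Delta$, the set $Q=U\cap V\cap\pi^{-1}(\operatorname{int}\Delta)$ belongs to a window with $r_Q=h_\Delta/N^2$ and $m_Q=C(\hat\mu_\Delta+h_\Delta\beta_V(D_\Delta))$.
\end{claim}
\begin{subproof}
By \eqref{eq:kept} and Claim~\ref{cl:fibers}(ii), at least half of the disc allowed for a vertex of a kept triangle is fine. Move these vertices independently to uniformly chosen fine points. Let $X_e$ and $Z_e$ be the slices over an edge $e$ of $\Delta$. The law of the line through $e$ has density $\lesssim1/h_\Delta$ with respect to the invariant measure on lines. Hence the coarea formula gives
\[
\E\,\cc(X_e)\lesssim\hat\mu_\Delta/h_\Delta,\qquad\E\M(Z_e)\lesssim\beta_V(D_\Delta)/h_\Delta\lesssim\delta.
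\]
Each triangle shares vertices with boundedly many others. For small $\delta$, Markov's inequality and the Lov\'asz local lemma give positions for which $\cc(X_e)\lesssim\hat\mu_\Delta/h_\Delta$ and $\M(Z_e)\le0.1$ on every edge of every kept triangle.

A subscript $\Delta$ denotes restriction to $\pi^{-1}\Delta$. We orient slices so that, for $e=[u,v]$,
\[
\partial X_\Delta=(\partial X)_\Delta+\sum_{e\subset\partial\Delta}X_e,\qquad\partial Z_\Delta=\sum_{e\subset\partial\Delta}Z_e,\qquad\partial X_e=X_v-X_u-(\partial X)_e.
\]
Fix $\tilde X_u$ at each vertex. Then $b=\tilde X_v-\tilde X_u-Z_e$ satisfies $b\equiv\partial X_e$ and $|b(A)|\le0.85$ for all $A$. Lemma~\ref{lem:lift} gives $\tilde X_e\equiv X_e$ in $U^r$ with boundary $b$ and mass $\lesssim\cc(X_e)$. We choose it once for each edge, and put
\[
Z_Q=Z_\Delta+\sum_{e\subset\partial\Delta}\tilde X_e.
\]
This is a cycle congruent to $\sigma_Q$, and $\M(Z_Q)\lesssim\hat\mu_\Delta/h_\Delta+\beta_V(D_\Delta)\lesssim h_\Delta$. Lemma~\ref{lem:real} therefore gives $\Fill_\R(Z_Q)\lesssim\hat\mu_\Delta+h_\Delta\beta_V(D_\Delta)$. The other conditions on a window hold because
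\[
Q^{r_Q}\subset V^+\cap\pi^{-1}D_\Delta,\qquad\M(\sigma_Q)\lesssim\beta_V(D_\Delta)+\frac{\hat\mu_\Delta}{\kappa h_\Delta},\qquad m_Q\lesssim h_\Delta^2=N^4r_Q^2.
\]
\end{subproof}

If $r_Q>r_0$ then $h_\Delta>2t_n$, so (c) follows from bounded overlap and \eqref{eq:omega}. In $\sum Z_Q$ and $\sum\sigma_Q$, the edges shared by two kept triangles cancel. The remaining edges belong to triangles with $h_\Delta\ge w'/3$. So both sums have mass $\lesssim m/(\kappa w')$. This proves (b) and shows $r'\M(\sigma_{U'})\le m/8$.

Finally, $(U')^{r'}$ is covered by $U^{r/2}\setminus E$ and the sets $V^+\cap\pi^{-1}\Omega_V$. Its measure is $\lesssim(1/H+\epsilon^{1/16})m$, and (a) follows.
\end{proof}

\begin{theorem}\label{thm:window}
There is $K=O(\log N)$ such that every window satisfies
\[
\Fill_\Z(\partial(S\res U)-Z)\le K\sqrt{m(m+L)},\qquad\text{where }L=r_0|T|(U).
\]
\end{theorem}
\begin{proof}
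We may assume $m>0$. Put $U_0=U$. Apply Lemma~\ref{lem:cut} to $U_g$, with scale $r\Lambda_1^{-g}$ and bound $4^{-g}m$, to obtain $U_{g+1}$ and the windows of generation $g$. Stop at the first $G\ge0$ with $r\Lambda_1^{-G}<\Lambda_1r_0$. Define
\[
P_1=-Z,\qquad P_{g+2}=P_{g+1}+\sum_{\text{generation }g}Z_Q\quad(0\le g<G),\qquad P_{G+2}=P_{G+1}+\partial(S\res U_G).
\]
Then
\begin{equation}\label{eq:split}
\partial(S\res U)-Z=P_{G+2}+\sum_Q\big(\partial(S\res Q)-Z_Q\big),
\end{equation}
so $P_{G+2}$ is integral. By (a) and (c), $\Fill_\R(P_g-P_{g-1})\lesssim4^{-g}m/\kappa$. The masses of the $P_g$ are controlled by (b) and by $\M(\partial(S\res U_G))\le\Lambda_1^G(m+\Lambda_1L)/r$. So Theorem~\ref{thm:round} applies with $Cm/\kappa$ in place of $m$ and $\Lambda_1^2(1+L/m)$ in place of $\Lambda$. Since $\log(1+x)\le\sqrt x$, it gives
\[
\Fill_\Z(P_{G+2})\le K_0\sqrt{m(m+L)},\qquad K_0=C(\epsilon,H,\kappa)\log N.
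\]
If $r<\Lambda_1r_0$, then $G=0$ and the theorem holds with $K_0$.

Otherwise we induct on $\lceil\log_2(r/r_0)\rceil$. In \eqref{eq:split} use the constant $K_0$ for the windows with $r_Q\le r_0$ and the constant $K$ for the others. The sets $Q$ are disjoint, so by (c) and Cauchy--Schwarz generation $g$ costs $\lesssim2^{-g}(K_0+\epsilon^{1/32}K)\sqrt{m(m+L)}$. The total is at most $C(K_0+\epsilon^{1/32}K)\sqrt{m(m+L)}$ with $C$ numerical. We choose $\epsilon$ so that $C\epsilon^{1/32}\le\frac12$, and take $K=2CK_0$.
\end{proof}

We can now remove the stability assumption.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every integral $1$-cycle $T_0$ in $\R^N$, $N\ge2$, satisfies
\[
\Fill_\Z(T_0)\le C\log N\cdot\Fill_\R(T_0).
\]
\end{theorem}
\begin{proof}
Enlarging the ambient space changes neither filling area, so we may assume $N\ge N_0$. By Federer's formula $\Fill_\R(T_0)=\lim\Fill_\Z(qT_0)/q$ \cite[5.8]{Fed74}, it suffices to prove $\Fill_\Z(T_0)\le C\log N\cdot\M(S_0)$ for every $q$ and every $S_0\in\Ch_2$ with $\partial S_0=T_0$.

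Fix $r_0>0$ and a closed ball $B\supset\spt S_0$. Let $\mathcal S$ be the set of $2$-chains in $B$ with integral boundary, and put
\[
\Psi(S)=\cc(S)+\tfrac12\kappa^2r_0\M(\partial S).
\]

\begin{claim}
There are $K_1=O(\log N)$ and $K_2=K_2(r_0)$ such that, for the metric
\[
d(S,S')=\frac{\Fill_\Z(\partial S-\partial S')}{K_1}+\frac{\M(S-S')+\M(\partial S-\partial S')}{K_2},
\]
every nonzero $S\in\mathcal S$ admits $S'\in\mathcal S\setminus\{S\}$ with $d(S,S')\le\Psi(S)-\Psi(S')$.
\end{claim}
\begin{subproof}
The choice $U=B$, $Y=0$ shows that $S$ is unstable at large scales. Let $R$ be the infimum of the scales $r\ge r_0$ at which it is unstable, and let $U$ and $Y$ violate \eqref{eq:stable} at a scale $r\in[R,2R]$. The violation persists if we intersect $U$ with $B$ and push $Y$ forward by the nearest point projection onto $B$. Then $S'=S-S\res U+Y$ lies in $\mathcal S$. Put $L=r_0|\partial S|(U)$ and
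\[
\gamma=\mu(U)-\cc(Y)>\kappa^2\big(\mu(U^r)+r\M(\sigma_U)+r\M(\partial Y)\big).
\]
Since $\partial S'=\partial S-(\partial S)\res U-\sigma_U+\partial Y$, we have
\[
\Psi(S)-\Psi(S')\ge\tfrac12(\gamma+\kappa^2L)>0.
\]
Also $\M(Y)\le\mu(U)/\kappa\le\gamma/\kappa^3$. So $(U,\partial Y,r,2\gamma/\kappa^3)$ is a window, and $S$ is stable on $[r_0,R)$. Theorem~\ref{thm:window} gives $\Fill_\Z(\partial S-\partial S')\le K(2\gamma/\kappa^3+L)$. The masses of $S-S'$ and of its boundary are at most $C(\kappa,r_0)(\gamma+L)$. The claim follows with $K_1=8K/\kappa^3$.
\end{subproof}

The metric $d$ is complete, because rectifiable currents are closed under convergence in mass and $\Fill_\Z\le\M^2$. The function $\Psi\ge0$ is continuous. Ekeland's variational principle gives $S\in\mathcal S$ with $d(S_0,S)\le\Psi(S_0)-\Psi(S)$, and with $d(S,S')>\Psi(S)-\Psi(S')$ for all $S'\ne S$. By the claim, $S=0$. Hence
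\[
\Fill_\Z(T_0)\le K_1\Psi(S_0)\le K_1\big(2\M(S_0)+r_0\M(T_0)\big).
\]
Since $K_1$ depends on neither $r_0$ nor $q$, letting $r_0\to0$ finishes the proof.
\end{proof}

\section{The Flat Norm and Multiples of a Curve}

The least area bound passes to the flat norm by slicing, as it does in \cite{GMRT}. The input need not be a cycle.

\begin{corollary}\label{cor:flat}
Every integral $1$-current $T$ in $\R^N$, $N\ge2$, has an integral decomposition $T=X_I+\partial S_I$ with $\M(X_I)+\M(S_I)\le C\log N\cdot\F(T)$.
\end{corollary}
\begin{proof}
Let $T=X+\partial S$ be optimal for $\F$. Then $X$ and $S$ are normal \cite{IKV}. In $\R\times\R^N$, the integral cycle $\partial([0,1]\times T)$ bounds $[0,1]\times X+\{1\}\times S-\{0\}\times S$, which has mass at most $2\F(T)$. By Theorem~\ref{thm:main} it bounds an integral current $Y$ of mass $O(\log N)\F(T)$.

Choose $h\in(0,1)$ such that the slice $Y_h$ at height $h$ is integral and has mass at most $\M(Y)$. Let $Y^-$ be the part of $Y$ below $h$. Then $\partial Y^-=Y_h-\{0\}\times T-[0,h]\times\partial T$. The projection $p$ to $\R^N$ kills the last term, so we may take $X_I=p_\#Y_h$ and $S_I=-p_\#Y^-$.
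\end{proof}

We also obtain a logarithmic bound in Almgren's problem on multiples, and in R.~Young's nonorientability theorem for surfaces. It is uniform in the multiplier.

\begin{corollary}
Let $q\ge1$ and $N\ge2$. Every integral $1$-current $T$ in $\R^N$ satisfies $q\,\F_\Z(T)\le C\log N\cdot\F_\Z(qT)$. If $A$ is an integral $2$-current in $\R^N$ whose boundary is divisible by $q$, then some integral cycle of mass at most $C\log N\cdot\M(A)$ is congruent to $A$ mod $q$.
\end{corollary}
\begin{proof}
For the first statement use $q\,\F(T)\le\F_\Z(qT)$. For the second, take $A-qY$, where $Y$ is a least area integral filling of $\partial A/q$.
\end{proof}

\section{Discussion}

The rounding step, Theorem~\ref{thm:round}, does not involve the dimension. The factor $\log N$ in \eqref{eq:main} comes only from the number of scales used in Lemmas~\ref{lem:density} and~\ref{lem:cut}. This paper proves upper bounds only and does not show that the logarithm is necessary. We have made no effort to optimize the absolute constant, which is very large.

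The argument is specific to curves. It decomposes a cycle into loops, and it uses the fact that area scales like the Dirichlet energy. The results of \cite{RY,GMRT} cover cycles of all dimensions. Bounding their constants by the present approach would require a substitute for Lemma~\ref{lem:euler} in which closed surfaces take the place of loops.

\end{document}
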